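\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
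\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title{Perfect complexes on $\mathrm{Bun}_G$ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a simple, simply connected group $G$ and a smooth projective curve $X$ over an algebraically closed field of any characteristic, we determine the category of perfect complexes of bounded Tor-amplitude on $\Bun_G$. It has a full semiorthogonal decomposition whose blocks are indexed by an integer level and a dominant weight. Each block of weight $\sum\lambda_i\omega_i$ is the derived category of $\prod_i\Sym^{\lambda_i}X$. In particular, every such complex is built from the determinant line bundle and the index complexes of the universal bundle. This proves a corrected form of a conjecture of Xu and Yau, and is a global counterpart of the description of jets on $\Bun_G$ in terms of powers of the curve.
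\end{abstract}
\maketitle

\section{Introduction}

\subsection{} Fix an algebraically closed field $k$, a smooth connected projective curve $X$ of genus $g$ over $k$, and a simple, simply connected group $G$. Many linear objects attached to the stack $\Bun_G$ can be rewritten on powers of $X$. For jets at a point, this goes back to \cite{BD,BG} in characteristic $0$ and was proved by Grantcharov \cite{Gr} in all characteristics. For cohomology, it is the theorem of Atiyah and Bott \cite{AB}. It is natural to ask for the same description of the whole derived category. For a dominant weight $\lambda=\sum\lambda_i\omega_i$, put
$$X^{(\lambda)}:=\prod_i\Sym^{\lambda_i}X,$$
and let $\cL$ be the positive generator of $\Pic(\Bun_G)$.

For the moduli space of stable bundles of rank $2$ and fixed odd determinant, a decomposition into symmetric powers was conjectured by Narasimhan and in \cite{BGM}, and proved in \cite{TT,Tev}. For the stack, Xu and Yau \cite{XY} constructed semiorthogonal blocks $\cL^c\otimes D^b(\Sym^nX)$ when $G=SL_2$. They conjectured that, for every $G$, blocks $\cL^c\otimes D^b(X^{(\lambda)})$ with $0\le c<2h^\vee$ exist and leave no remainder. Blocks for general $G$ were constructed by Xu \cite{X}, using the highest weight structure on representations of the current algebra. These works are in characteristic $0$, and the last two rely on Teleman's Borel--Weil--Bott theorem \cite{Te98}.

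Our main result is Theorem \ref{main}. Let $\Perf^b$ denote the category of perfect complexes whose Tor-amplitude is bounded on the whole stack. In every characteristic there is a full semiorthogonal decomposition
$$\Perf^b(\Bun_G)=\big\langle\,\cL^c\otimes\cA_\lambda\ :\ c\in\mathbf Z,\ \lambda\text{ dominant}\,\big\rangle,\qquad \cA_\lambda\simeq D^b(X^{(\lambda)}).$$
This differs from the conjecture in \cite{XY} in two necessary ways. All levels must be allowed, since $\cL^{-1}$ is right orthogonal to the blocks of nonnegative level. The amplitude must be bounded, since this holds for any finite extension of objects of the blocks. Corollary \ref{AB} deduces an Atiyah--Bott theorem for $\Perf^b(\Bun_G)$ and computes its algebraic $K$-theory.

To the best of our knowledge, the generation statement is new in every characteristic, and the whole theorem is new in characteristic $p$. We claim no novelty for the existence of semiorthogonal blocks in characteristic $0$.

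As an application, Theorem \ref{stable} embeds an explicit set of blocks in the derived category of the moduli space of stable bundles of any coprime rank and degree, again in every characteristic. For characteristic $0$, compare \cite{LM,X}. We do not prove that these blocks generate that category.

\subsection{} Section \ref{weights} introduces the weights of a complex at bundles induced from the maximal torus. In Section \ref{levels}, we show that bounded amplitude forces these weights to grow at most linearly, at an integral rate. In Section \ref{Hecke}, we construct Hecke operators that lower the highest weight, and compute the cohomology of a complex whose highest weight is zero. Section \ref{decomposition} proves the decomposition, and Section \ref{moduli} restricts it to stable bundles.

\subsection{Sources of the method} Section \ref{levels} is in the spirit of the Babylonian tower theorem \cite{BV}. It uses Drinfeld's stack of rank $2$ bundles with a section, familiar from \cite{Th}. Estimating local cohomology by weights is the method of \cite{Te00,HL}. The operators of Section \ref{Hecke} were suggested by the relation between Weyl and Demazure modules \cite{FL}. Lemma \ref{contractible} adapts the contractibility arguments of \cite{Ga,Bar}; for perfect complexes in characteristic $0$, see \cite{R}. For $SL_2$, the kernel $\bV_\lambda$ of Subsection \ref{symmetric} is that of \cite{LN,TT,XY}.

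\section{Weights on $\Bun_G$}\label{weights}

This section fixes notation and recalls the results that we take from the literature.

\subsection{Conventions} Functors, including $\Hom$ and fibers, are derived unless we say otherwise. A perfect complex $F$ has \emph{amplitude $[a,b]$} if all its fibers have cohomology in degrees $[a,b]$. On a smooth stack, depth considerations give two standard facts.
\begin{itemize}
\item[(A1)] Removing a closed substack of codimension $>q$ does not change $H^j(F)$ for $j<a+q$.
\item[(A2)] Every irreducible component of the support of $F$ has codimension at most $b-a$.
\end{itemize}
If $S$ is smooth and projective, then $\Perf(S)=D^b(S)$ has a generator, and every cohomological functor on it with values of finite total dimension is representable \cite{BvdB}. Hence exact functors between such categories have both adjoints.

We allow a twist. Fix an exact sequence of reductive groups $1\to G\to\hat G\to\Gm\to1$ and a line bundle $\delta$ on $X$. Let $\cB$ be the smooth stack of $\hat G$-bundles whose induced line bundle is identified with $\delta$. For $\hat G=G\times\Gm$ this is $\Bun_G$. For $\hat G=GL_r$ it classifies vector bundles of determinant $\delta$.

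Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup, and $\hat T\supset T$ the maximal torus of $\hat G$. We write $\alpha_i,\omega_i,\omega_i^\vee$ for the simple roots, fundamental weights and fundamental coweights, $\theta$ for the highest root, and $W$ for the Weyl group. Let $\iota$ be the $W$-equivariant linear map from coweights to weights with $\iota(\theta^\vee)=\theta$. The \emph{height} of a weight is the integer $|\chi|:=\langle\chi,2\rho^\vee\rangle$.

\subsection{Split bundles} A \emph{split bundle} is a $\hat T$-bundle $P$ whose induced line bundle is identified with $\delta$. Split bundles form a stack $\cT$, which maps to $\cB$. Write $P_\chi$ for the line bundle attached to a character $\chi$ of $\hat T$. Define a rational coweight $\mu(P)$ by
$$\langle\alpha,\mu(P)\rangle=-\deg P_\alpha\quad\text{for all roots }\alpha.$$
The values of $\mu$ form a coset of the coroot lattice. They index the components of $\cT$, each of which is of finite type. For a cocharacter $\kappa$ of $T$ and a divisor $D$, define $P[\kappa D]$ by $P[\kappa D]_\chi=P_\chi(-\langle\chi,\kappa\rangle D)$. Then $\mu(P[\kappa D])=\mu(P)+\deg(D)\kappa$.

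We call $P$ \emph{$N$-deep} if $\langle\alpha_i,\mu(P)\rangle\ge N$ for all $i$. A statement holds \emph{for deep $P$} if, for some $N$, it holds for all $N$-deep $P$.

\begin{lemma}\label{degenerate}
Let $M\subseteq\hat G$ be a standard Levi subgroup, and $\cB_M$ the analogue of $\cB$ for $M$.
\begin{enumerate}
\item Let $U\subset\cB_M$ be a quasi-compact open substack and $N$ an integer. There is a finite set of values of $\mu$, with $\langle\alpha_j,\mu\rangle\geq N$ for all simple roots of $M$, such that the closure of every point of $U$ contains a split bundle with $\mu$ in this set.
\item Each component of $\cB_M$ has quasi-compact open substacks whose complements have arbitrarily large codimension.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite{DS}, every bundle has Borel reductions of arbitrarily large depth, and the stacks of sufficiently deep reductions are smooth over $\cB_M$. Finitely many of their images cover $U$. A Borel bundle degenerates to its associated torus bundle, which gives (1). For (2), use canonical reductions \cite{Beh}. The bundles of instability type $\vartheta$ form a bounded family of codimension at least $\sum(\langle\alpha,\vartheta\rangle+g-1)$, the sum being over the roots of $M$ that are positive on $\vartheta$.
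\end{proof}

Let $S$ be a smooth projective variety and $F\in\Perf^b(\cB\times S)$. Since $T$ acts on every split bundle by automorphisms,
$$F|_{\cT\times S}=\bigoplus_\chi F^\chi .$$
We call $\chi$ a \emph{weight of $F$ at $P$} if $F^\chi|_{P\times S}\ne0$. In that case $w\chi$ is a weight at $wP$ for all $w\in W$. By Lemma \ref{degenerate}(1), a complex with no weights at deep bundles is zero.

\begin{definition}
Let $\tp(F)\in\mathbf Z\cup\{\pm\infty\}$ be the infimum of the integers $h$ such that, for deep $P$, all weights of $F$ at $P$ have height at most $h$.
\end{definition}

The modifications of a split bundle $P$ at a point $y\in X$ form an affine Grassmannian $\Gr$. The torus $T$ acts on it through $\mathrm{Aut}(P)$, with fixed points $t^\kappa=P[\kappa y]$. By \cite{F} and \cite[\S4.2]{BH}, $\Pic(\cB)$ is freely generated by a line bundle $\cL$ that restricts to the ample generator on $\Gr$. Its weights at $P[\kappa y]$ and $P$ differ by $\iota(\kappa)$. Together with $W$-equivariance, this gives
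\begin{equation}\label{weight of L}
\text{the weight of $\cL$ at $P$ is }\iota(\mu(P)).
\end{equation}

\subsection{Leading weights on Schubert varieties} Since $G$ is simply connected, the following facts hold in every characteristic \cite{F}. The ind-scheme $\Gr$ is the union of its reduced Schubert varieties. Schubert varieties in $\Gr$ and in the affine flag variety are normal, and Bott--Samelson maps $f$ onto them satisfy $f_*\cO=\cO$. Consequently convolution maps have the same property.

\begin{lemma}\label{leading}
Let $Z$ be such a Schubert variety, or a projective line on which $T$ acts by a root. Let $\xi$ be a regular cocharacter and $z_\xi=\lim_{t\to0}\xi(t)z$ for general $z\in Z$. Let $F$ be a $T$-equivariant perfect complex on $Z$.
\begin{enumerate}
\item Every weight of $H^j(Z,F)$ is a sum $\chi+\eta$ of one of two kinds. Either $\chi$ occurs in $H^j(F|_{z_\xi})$ and $\langle\eta,\xi\rangle\le0$, or $\chi$ occurs in $H^{j'}(F|_z)$ for a fixed point $z$ and some $j'<j$, and $\langle\eta,\xi\rangle<0$.
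\item If the $\xi$-weights of $F$ at all fixed points are at most $h$, then $R\Gamma(Z,F)\to F|_{z_\xi}$ is an isomorphism in $\xi$-weight $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
After pulling back to a Bott--Samelson resolution, we may assume $Z$ is smooth with finitely many $\xi$-fixed points. Filter $R\Gamma(Z,F)$ by local cohomology along the attracting cells. Consider a cell with center $z$, tangent space $U$ and normal space $U'$. Its contribution has a filtration with associated graded
$$F|_z\otimes\Sym(U^*)\otimes\Gamma(U')\otimes\det U'\,[-\dim U'],$$
where $\Gamma$ denotes divided powers. Both $U^*$ and $U'$ have negative $\xi$-weights, and $U'=0$ only for the open cell.
\end{proof}

\section{Levels}\label{levels}

Here we show that a bound on the amplitude of a complex controls its weights.

\subsection{The rank one estimate}

\begin{lemma}\label{rank one}
Let $F\in\Perf^b(\cB)$ have amplitude $[a,b]$, and put $C=b-a+1$. Let $\alpha$ be a root and $\chi$ a weight of $F$ at $P$, with
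$$\langle\alpha,\mu(P)\rangle>2C+2g,\qquad \langle\chi,\alpha^\vee\rangle<0.$$
Then there are an effective divisor $D$ of degree $0\le j\le C$ and an integer $m\ge\max(j,1)$ such that $\chi+m\alpha$ is a weight of $F$ at $P[-\alpha^\vee D]$.
\end{lemma}
\begin{proof}
Let $G_\alpha$ be generated by $\hat T$ and the root subgroups of $\pm\alpha$. Its derived group is $SL_2$. Choose a character $\varpi$ of $\hat T$ with $\langle\varpi,\alpha^\vee\rangle=1$, and put $E_1=P_\varpi$ and $E_2=P_{\varpi-\alpha}$. The $G_\alpha$-bundles with the same abelianization as $P$ are the rank $2$ bundles $E$ with determinant $E_1\otimes E_2$.

Pull $F$ back to the stack of these bundles, and keep the summand on which the central subgroup $\ker(\alpha|_T)$ acts by $\chi$. Call it $F$ again. Its weights lie in $\chi+\mathbf Z\alpha$, and we measure them by $\alpha^\vee$. Put
$$w=\langle\chi,\alpha^\vee\rangle<0,\qquad e=\deg E_2-\deg E_1>2C+2g.$$

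Let $Z$ classify triples consisting of such a bundle $E$, a line $\ell$, and a nonzero map $s:\ell\otimes E_1\to E$. This stack is smooth, because $\mathfrak{sl}(E)\to \mathcal{H}om(\ell\otimes E_1,E)$ is generically surjective. Put $F(w)=F\otimes\ell^{-w}$. We compute its cohomology on two open substacks.

Let $Z_j$ be the locus where $s$ vanishes on a divisor $D$ of degree $j$. It is smooth of codimension $j$, and classifies extensions of $E_2(-D)$ by $E_1(D)$, modulo $\Gm$. For $j\le C$, it is the quotient by $\Gm$ of a vector bundle of weight $2$ over $\Sym^jX$. Its normal space at a split extension is
$$H^0\big(\mathcal{H}om(\ell\otimes E_1,E_2(-D))|_D\big),$$
which has weight $-2$. So the local cohomology of $F(w)$ along $Z_j$ vanishes unless $F$ has a weight at least $w+2j$ at some $E_1(D)\oplus E_2(-D)$. Suppose the lemma fails, and put $Z'=\bigcup_{j\le C}Z_j$. Then
$$R\Gamma(Z',F(w))=R\Gamma(Z_0,F(w))=F^\chi|_P,$$
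which is nonzero in some degree at most $b$.

Next, let $Z''$ be the locus where $H^1(X,E_1^{-1}\otimes E)=0$. Over its image in the stack of bundles, it is a projective bundle of relative dimension $e+1-2g>b-a$. Since $w<0$, the cohomology of $F(w)$ on $Z''$ vanishes in degrees at most $b$.

By (A1), these computations are contradictory once $Z'\cap Z''$ has complement of codimension $>C$ in both $Z'$ and $Z''$. This is clear in $Z''$. A point of $Z_j\setminus Z''$, with $j\le C$, admits a nonzero map $E\to E_1\otimes\Omega_X$. For degree reasons, its restriction $u:E_1(D)\to E_1\otimes\Omega_X$ is nonzero. The extension class is then killed by $u$, which imposes at least $e-j+1-g$ independent conditions. Up to scalar, $u$ depends on at most $g-1$ parameters. Hence the codimension is at least $e-j+2-2g>C$.
\end{proof}

\begin{cor}\label{dominant}
Let $F\in\Perf^b(\cB\times S)$, with $\tp(F)=h$ finite. For deep $P$, every weight of $F$ at $P$ of height $h$ is dominant. In particular, $h\ge0$.
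\end{cor}
\begin{proof}
Otherwise Lemma \ref{rank one}, applied to a simple root and a point of $S$, gives weights of height $>h$ at arbitrarily deep bundles.
\end{proof}

Thus $\tp(F)<0$ implies $\tp(F)=-\infty$. We call such complexes \emph{negative}.

\subsection{Growth of weights}

\begin{prop}\label{growth}
Let $F\in\Perf^b(\cB)$.
\begin{enumerate}
\item $F\otimes\cL^{-c}$ is negative for $c\gg0$.
\item If $F$ is negative, then $\tp(F\otimes\cL)<\infty$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $i$, and let $M$ be the Levi subgroup with simple roots $\alpha_j$, $j\ne i$. The components of $\cB_M$ are indexed by $n=\langle\omega_i,\mu\rangle$, which runs over a coset of $\mathbf Z$. We first prove the following statement.

\smallskip
$(\ast)$ \emph{For every $N$ there is $R$, depending on $F$ only through its amplitude, with this property. Any value of $\langle\chi,\omega_i^\vee\rangle$ attained by a weight of $F$ at a split bundle in the component $n$ is attained there at a split bundle with $N\le\langle\alpha_j,\mu\rangle\le R$ for all $j\ne i$.}
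\smallskip

Indeed, $\omega_i^\vee$ is central in $M$, so $F|_{\cB_M}$ decomposes by $\omega_i^\vee$-weight. By (A2) and Lemma \ref{degenerate}(2), the support of any nonzero summand on a given component meets a fixed quasi-compact open substack. Now apply Lemma \ref{degenerate}(1). The bound is uniform in $n$, because twisting by the center of $M$ permutes the components with finitely many orbits.

Let $f_i^c(n)$ be the maximum of $\langle\chi,\omega_i^\vee\rangle$ over the weights of $F\otimes\cL^{-c}$ at split bundles in the component $n$. By $(\ast)$, it is finite or $-\infty$. Write $\iota(\alpha_i^\vee)=d_i\alpha_i$. By \eqref{weight of L}, $f^c_i(n)=f_i^0(n)-cd_in$. We claim that there are $n_0>0$ and $C'$, independent of $c$, such that
\begin{equation}\label{recurrence}
n\ge n_0,\quad f_i^c(n)<0\quad\Longrightarrow\quad f_i^{c-1}(n)\le\max_{n-C'\le n'<n}f_i^{c-1}(n').
\end{equation}

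Assume $f_i^c(n)$ is finite, and attain it by a weight $\chi$ at a bundle $P$ as in $(\ast)$, with $N=0$. After applying the Weyl group $W_M$ to both, we may assume $\chi$ is $M$-antidominant. The coweight $\theta^\vee$ is a positive multiple of $\omega_i^\vee$ plus a nonnegative combination of the $\alpha_j^\vee$ with $j\ne i$. Hence $\langle\chi,\theta^\vee\rangle<0$. Also, $\langle\theta,\mu(P)\rangle$ is a positive multiple of $n$ up to a bounded error. So for large $n$, Lemma \ref{rank one} applies with $\alpha=\theta$. Maximality excludes $j=0$. Put $n'=n-j\langle\omega_i,\theta^\vee\rangle$. Then
$$f_i^c(n')\ge f_i^c(n)+j\langle\theta,\omega_i^\vee\rangle=f_i^c(n)+d_i(n-n'),$$
which proves \eqref{recurrence}.

(1) Choose $c$ so that $f_i^c<0$ on $[n_0,n_0+C']$ for all $i$. Suppose $n\geq n_0$ is minimal with $f_i^c(n)\ge0$. Let $c'>c$ be minimal with $f_i^{c'}(n)<0$. Then \eqref{recurrence} gives
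$$0\le f_i^{c'-1}(n)\le\max_{n'} f_i^{c'-1}(n')\le\max_{n'} f_i^c(n')<0,$$
a contradiction. So $f_i^c(n)<0$ for all $i$ and $n\ge n_0$. Since $\rho^\vee=\sum\omega_i^\vee$, the complex $F\otimes\cL^{-c}$ is negative.

(2) Call $c$ \emph{good} if $f_i^c(n)<0$ for all $i$ and $n\gg0$. We have just seen that all large $c$ are good. If $c$ is good, then \eqref{recurrence} shows that every $f_i^{c-1}(n)$ is bounded above as $n\to\infty$. So it suffices to show that $0$ is good.

Otherwise, some $c\ge1$ is good while $c-1$ is not. The complex $F'=F\otimes\cL^{1-c}$ is negative. All $f_j^{c-1}$ are bounded above, and for some $i$ we have $f_i^{c-1}(n)\ge0$ for arbitrarily large $n$.

Fix $N$ and take such an $n$ very large. By $(\ast)$, $F'$ has a weight $\chi$ with $\langle\chi,\omega_i^\vee\rangle\ge0$ at a bundle $P$ such that $\mu(P)$ is within a bounded distance of the ray through $\omega_i^\vee$. Thus $P$ is $N$-deep, and $\langle\omega_j,u\mu(P)\rangle$ is large for all $j$ and all $u\in W_M$. Hence the heights $|u\chi|$ have an upper bound independent of $N$. Their sum is nonnegative, since $\sum_uu\chi$ is a nonnegative multiple of $\omega_i$. So $|\chi|$ has a lower bound independent of $N$. This contradicts $\tp(F')=-\infty$.
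\end{proof}

\section{Hecke operators and cohomology}\label{Hecke}

The goal of this section is Proposition \ref{cohomology}, which computes the cohomology of a complex with $\tp\le0$ from a single fiber. We begin with the operators that reduce the general case to this one.

\subsection{Lowering operators} Put $\nu=2\rho^\vee$. Let $\cH$ classify a point $y\in X$, objects $P,P'$ of $\cB$, and an isomorphism between them off $y$ of relative position at most $\nu$. Let $p,p':\cH\to\cB\times X$ record $(P,y)$ and $(P',y)$. Both are fibrations, locally trivial in the smooth topology, with fiber $Y=\overline{G[[t]]\,t^\nu}$. The locus $\cH^\circ$ of relative position exactly $\nu$ has complement of codimension at least $2$. On $\cH^\circ$, the modification determines a point $\beta$ of the flag variety of $P_y$. For split $P$ and $P'=P[\nu y]$, this point is the opposite Borel subgroup $B^-$.

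Extend each $\omega_i$ to $\hat T$. Let $\cO(\omega_i)$ be the equivariant line bundle on the flag variety with weight $\omega_i$ at $B^-$. Its space of sections $V_i$ has highest weight $\omega_i$. For a Borel subgroup $\mathsf b$, let $l_{\mathsf b}\subset V_i$ be its highest weight line. A generator of $l_{\mathsf b}$ vanishes on a reduced irreducible Schubert divisor.

Let $\cI_i$ be the underived direct image of $\beta^*\cO(-\omega_i)$ from $\cH^\circ$ to $\cH$. Let $\hat\cH\to\cH$ be the bundle of flags $\mathsf b$ in $P_y$. Let $\hat\cH_i\subset\hat\cH$ be the closure of the divisor where $l_{\mathsf b}$ vanishes at $\beta$. By normality, we have an exact sequence on $\hat\cH$:
\begin{equation}\label{incidence}
0\to\cI_i\to l^{-1}\to l^{-1}|_{\hat\cH_i}\to0.
\end{equation}
By equivariance, these sheaves are flat over $(P,y,\mathsf b)$ and over $(P',y)$. We obtain three functors $\Perf^b(\cB\times S)\to\Perf^b(\cB\times S\times X)$:
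$$HF=p_*p'^*F,\qquad\Psi_iF=p_*(\cI_i\otimes p'^*F),\qquad\Psi_i^tF=p'_*(\cI_i\otimes p^*F).$$

\begin{prop}\label{lowering}
Suppose $\tp(F)\le h$, and let $|\chi|=h$.
\begin{enumerate}
\item We have $\tp(HF)\le h$ and $\tp(\Psi_iF)\le h-|\omega_i|$.
\item For deep $P$ there is an exact triangle, in families over $\cT\times S\times X$,
\begin{equation}\label{difference}
(\Psi_iF)^{\chi-\omega_i}|_{(P,y)}\otimes (P_{\omega_i})_y\longrightarrow F^\chi|_{P[\nu y]}\longrightarrow F^\chi|_{P[(\nu-\alpha_i^\vee)y]}.
\end{equation}
The first map is restriction to $t^\nu\in Y$.
\item If $\langle\chi,\alpha_i^\vee\rangle\neq0$ and $(\Psi_iF)^{\chi-\omega_i}$ vanishes at deep bundles, then so does $F^\chi$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y_i\subset Y$ be the fiber of $\hat\cH_i$ over $(P,y,B)$. It is a Schubert divisor. The sequence \eqref{incidence} gives a triangle
$$(\Psi_iF)|_{(P,y)}\otimes(P_{\omega_i})_y\to R\Gamma(Y,F)\to R\Gamma(Y_i,F).$$
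Apply Lemma \ref{leading} with $\xi=2\rho^\vee$. The general point of $Y$ flows to $t^\nu$. To prove (1) and (2), we must check that the general point of $Y_i$ flows to $t^{\nu-\alpha_i^\vee}$.

The attracting set of $t^\kappa$ in $Y$ has codimension $\langle\rho,\nu-\kappa\rangle$, and its closure contains $t^{\kappa'}$ only if $\kappa'\le\kappa$; see \cite{MV} and \cite[\S5.3]{Z}. Since $t^\nu\notin Y_i$, the limit is $t^{\nu-\alpha_j^\vee}$ for some $j$. Since $Y_i$ contains $t^{s_i\nu}=t^{\nu-2\alpha_i^\vee}$, we have $j=i$.

For (3), fix a point of $S$. By \eqref{difference}, we have $F^\chi|_{P[\alpha_i^\vee y]}\simeq F^\chi|_P$ in families of $(P,y)$. So for fixed $n$ and deep $P$, the pullback of $F^\chi$ to $X^n$ along $(y_1,\dots,y_n)\mapsto P[\alpha_i^\vee\sum y_j]$ is a constant complex.

Choose a pencil $\mathbf P^1\subset|D_0|$ of divisors of some degree $n$, and a smooth projective curve $\Sigma\to X^n$ covering it. The universal divisor on $X\times\mathbf P^1$ has class $\cO(D_0)\boxtimes\cO(1)$. Hence the pullback of $F^\chi$ to $\Sigma$ is also
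$$F^\chi|_{P[\alpha_i^\vee D_0]}\otimes\cO_\Sigma(-\langle\chi,\alpha_i^\vee\rangle).$$
This line bundle has nonzero degree, so the complex is constant only if it is zero.
\end{proof}

Restriction to the base point $t^0\in Y$ gives a map $HF\to F$.

\begin{lemma}\label{invariance}
If $F\in\Perf^b(\cB)$ and $\tp(F)\le0$, then the cone of $HF\to F$ on $\cB\times X$ is negative.
\end{lemma}
\begin{proof}
For deep $P$ and $t^\kappa\in Y$, consider the restriction map on weight zero parts,
$$r_\kappa:R\Gamma(Y,F)^0\to F^0|_{P[\kappa y]}.$$
By Corollary \ref{dominant}, it suffices to show that $r_0$ is invertible. The map $r_\nu$ is invertible by Lemma \ref{leading}. The map $r_{\nu-\alpha_i^\vee}$ is invertible because $\Psi_iF$ is negative.

Let $\Lambda_{\kappa,i}\subset\Gr$ be the $T$-stable line joining $t^\kappa$ and $t^{\kappa-\alpha_i^\vee}$. It is the closure of the orbit of one of its ends under a root subgroup of $G[[t]]$. So it lies in $Y$ whenever both ends do. By Lemma \ref{leading}, $R\Gamma(\Lambda_{\kappa,i},F)^0$ restricts isomorphically to $t^\kappa$. For $\kappa=\nu$, the preceding paragraph shows that it also restricts isomorphically to the other end. Replacing $P$ by $P[(\kappa-\nu)y]$ gives the same statement for every $t^\kappa\in Y$.

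Thus $r_{\kappa-\alpha_i^\vee}$ is invertible whenever $r_\kappa$ is, provided both points lie in $Y$. We can pass from $\nu$ to $0$ by such steps, since the fixed points of $Y$ form a saturated set of coweights with highest element $\nu$.
\end{proof}

\subsection{Generic trivializations} The cohomology of a prestack is the limit of the cohomologies of the affine schemes of finite type mapping to it. It takes colimits of prestacks to limits, and satisfies \'etale descent.

Let $\Div=\bigsqcup_n\Sym^nX$ be the monoid of effective divisors. For an affine variety $U$, put
$$U^\gen(S)=\varinjlim_{D\in\Div(S)}U(X_S\setminus D).$$
The monoid $\Div(S)$ is cancellative and is filtered by divisibility. Hence any such colimit is a bar construction:
\begin{equation}\label{bar}
\varinjlim_D\mathcal Y_D=\big|\Div^\bullet\times\mathcal Y\big|,\qquad\mathcal Y=\bigsqcup_D\mathcal Y_D.
\end{equation}
We may restrict to $\deg D\ge n_1$ in $\mathcal Y$ without changing the result. For $\mathcal Y=\Div$ the result is a point.

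Fix a split bundle $P$. Let $\Gr_D$ classify objects of $\cB$ with an isomorphism to $P$ off $D$. These form the Beilinson--Drinfeld Grassmannian $\Gr_\Div\to\Div$. Put $\Gr^\gen=\varinjlim_D\Gr_D$. The torus $T$ acts on it through $\mathrm{Aut}(P)$.

\begin{lemma}\label{contractible}
For $F\in\Perf^b(\cB)$, pullback gives $R\Gamma(\cB,F)\simeq R\Gamma(\Gr^\gen/T,F)$.
\end{lemma}
\begin{proof}
Call a prestack $\mathcal Z$ \emph{acyclic} if $R\Gamma(\mathcal Z,\cO\otimes V)=V$ for every bounded below complex $V$ of vector spaces. We first show that $U^\gen$ is acyclic when $U=\{h\ne0\}$ is a nonempty principal open subset of $\mathbf A^m$.

We have $U^\gen=\varinjlim\mathcal Y_D$, where $\mathcal Y_D$ consists of the $f\in H^0(\cO(D))^m$ such that $h(f)$ is nonzero on every fiber. Let $n>2g-2$. The part $\mathcal Y_n$ of degree $n$ is open in the projective bundle over $\Pic^n(X)$ with fiber $\mathbf P(H^0(X,E)^{m+1})$ at $E$. Its complement is the locus where a fixed nonzero homogeneous polynomial vanishes identically on the $m+1$ sections. Evaluation at $n-2g+1$ distinct points is surjective, so this complement has codimension at least $n-2g+1$.

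Now $\Sym^nX\to\Pic^n(X)$ is also a projective bundle. Hence $\mathcal Y_n\to\Sym^nX$ induces an isomorphism on $H^j(\cO)$ for $j<n-2g$. Apply \eqref{bar} with $\deg D\geq n_1$, and let $n_1\to\infty$. This proves that $U^\gen$ is acyclic.

Finitely many translates of the big cell cover $G$, and all their intersections are of the form just considered. They induce an open cover of $G^\gen$. So $G^\gen$ is acyclic.

By \cite{DS}, a family $S\to\cB$ has a Borel reduction \'etale locally on $S$. So, locally on $S$, it is isomorphic to $P$ off a relative divisor. Since $P$ is generically trivial, $\Gr^\gen/T\to\cB\times BT$ is locally a product with fiber $G^\gen$. The lemma follows by descent, since $R\Gamma(BT,\cO)=k$.
\end{proof}

\begin{lemma}\label{exhaustion}
Over $\Sym^nX$, the ind-scheme $\Gr_\Div$ is an increasing union of $T$-stable flat projective subschemes $Y^{(m)}$. The fiber of $Y^{(m)}$ over $\sum n_yy$ is $\prod_y\overline{G[[t]]\,t^{mn_y\nu}}$.
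\end{lemma}
\begin{proof}
Define $Y^{(m)}$ by this formula over reduced divisors, and take the closure. Its pullback to $X^n$ is the image of the convolution variety with $m$ copies of $Y$ at each point. That variety is flat over $X^n$. On each fiber, the direct image of its structure sheaf is the structure sheaf of the stated product. By base change and Nakayama's lemma, the image is flat with the stated fibers.

Let $Z$ be a closed subscheme of finite type, and $I_m\subset\cO_Z$ the ideal of $Z\cap Y^{(m)}$. We must show $I_m=0$ for large $m$. Localize at a point $s$ of $\Sym^nX$, not necessarily closed, with maximal ideal $\mathfrak m$. Put $Z'=Z\cup Y^{(m)}$, and let $J$ be the ideal of $Y^{(m)}$ in $Z'$. Flatness gives $J\cap\mathfrak m\cO_{Z'}=\mathfrak mJ$. Since $\Gr$ is the union of its Schubert varieties, the fiber $Z'_s$ lies in $Y^{(m')}$ for some $m'\geq m$. Hence $I_{m'}\subset\mathfrak mI_m$.

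Iterating, $I_m$ eventually lies in any given power of $\mathfrak m\cO_Z$. Let $z$ be an associated point of $Z$ over $s$. By Krull's theorem, $I_m$ eventually has zero intersection with the maximal finite length submodule of $\cO_{Z,z}$. There are finitely many associated points of $Z$. So for large $m$ the ideal $I_m$ has no associated points, and it vanishes.
\end{proof}

\subsection{Cohomology of $\Bun_G$}

\begin{prop}\label{cohomology}
Let $F\in\Perf^b(\cB)$ with $\tp(F)\le0$. For deep $P$, restriction is an isomorphism
$$R\Gamma(\cB,F)\xrightarrow{\ \sim\ }F^0|_P .$$
In particular, $R\Gamma(\cB,\cO)=k$, and negative complexes have no cohomology.
\end{prop}
\begin{proof}
Let $F$ have amplitude $[a,b]$. Write $H_y$ for $H$ at the point $y$, and $C_y$ for the cone of $H_yF\to F$. By Lemma \ref{invariance}, there is $N$ such that all $C_y$ have only weights of negative height at $N$-deep bundles. Let $K$ be the maximum of $|\langle\alpha_i,\kappa\rangle|$ over all $i$ and all $t^\kappa\in Y$. For a complex $E$ with fibers in degrees at least $a-1$, consider the condition
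\begin{equation}\label{graded depth}
H^j(E|_P)\text{ has only weights of negative height if $P$ is }\big(N+K(j-a+1)\big)\text{-deep}.
\end{equation}
It holds for $C_y$ and is preserved by extensions. It is also preserved by each $H_y$, by Lemma \ref{leading}(1): the point $t^\nu$ increases the depth, while the other contributions lose at most $K$ in depth and come from a smaller cohomological degree. So \eqref{graded depth} holds for the cone of $H_{y_1}\cdots H_{y_s}F\to F$, for all $s$ and all points $y_1,\dots,y_s$.

Fix $q\geq b$, and let $P$ be $(N+K(q-a+1))$-deep. The cohomology of $F$ on a fiber of $Y^{(m)}$ is a complex of the form $(H_{y_1}\cdots H_{y_s}F)|_P$. Hence the map from its weight zero part to $F^0|_P$ has cone in degrees $>q$.

This lower bound is preserved by taking cohomology over $\Div^\bullet\times\Div$, by the limit over $m$, and by totalization. By \eqref{bar} and Lemmas \ref{contractible} and \ref{exhaustion}, the cone of $R\Gamma(\cB,F)\to F^0|_P$ lies in degrees $>q$. Letting $q$ grow shows that $R\Gamma(\cB,F)$ lies in degrees at most $b$. Taking $q=b$ then proves the proposition.
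\end{proof}

\section{The semiorthogonal decomposition}\label{decomposition}

We now construct the blocks, identify them, and prove that they generate.

\subsection{Construction of the blocks} For a dominant weight $\lambda$, choose an expression $\lambda=\omega_{i_1}+\dots+\omega_{i_n}$. Put
$$\Psi_\lambda=\Psi_{i_n}\cdots\Psi_{i_1},\qquad\bW_\lambda=\big(\Psi^t_{i_1}\cdots\Psi^t_{i_n}\cO\big)^\vee\in\Perf^b(\cB\times X^n).$$

\begin{definition}
For $A\in\Perf(X^n)$, put $\Phi_\lambda(A)=\pr_{\cB*}(\bW_\lambda\otimes A)$. Let $\cA_\lambda\subset\Perf^b(\cB)$ be the thick subcategory generated by these objects.
\end{definition}

\begin{lemma}\label{kernel}
The weights of $\bW_\lambda$ at every split bundle lie in the convex hull of $W\lambda$, and the component $\bW_\lambda^\lambda$ is a line bundle. The center of $G$ acts on $\bW_\lambda$ by $\lambda$.
\end{lemma}
\begin{proof}
Fix a regular dominant cocharacter $\xi$. Suppose that, at every split bundle, the $\xi$-weights of a complex $E$ are at least $-\langle\lambda',\xi\rangle$, and that the part where equality holds is a line of weight $-\lambda'$ in degree $0$. We prove the same for $\Psi_i^tE$ and $\lambda'+\omega_i$.

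Let $\hat Y$ and $\hat Y_i$ be the fibers of $\hat\cH$ and $\hat\cH_i$ over $(P',y)$, with $P'$ split. They are Schubert varieties in the affine flag variety. By \eqref{incidence}, there is a triangle
$$(\Psi_i^tE)|_{(P',y)}\to R\Gamma(\hat Y,E\otimes l^{-1})\to R\Gamma(\hat Y_i,E\otimes l^{-1}).$$
Apply Lemma \ref{leading} with $-\xi$. Both cohomology complexes have $\xi$-weights at least $-\langle\lambda'+\omega_i,\xi\rangle$. The general point of $\hat Y$ flows to $P=P'[-\nu y]$ with $\mathsf b=B$, where $l$ has weight $\omega_i$. This contributes a line of weight $-\lambda'-\omega_i$.

The general point of $\hat Y_i$ flows to a point with the same $P$, at which $l_{\mathsf b}$ vanishes on $B^-$. There $l$ has a weight $w\omega_i\ne\omega_i$. So $\hat Y_i$ contributes nothing in the extreme weight.

Induction, variation of $\xi$, and $W$-symmetry give the first two assertions. The last one holds because the center acts on $l$ by $\omega_i$.
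\end{proof}

Let $\cC_\lambda\subset\Perf^b(\cB)$ consist of the complexes with $\tp\le|\lambda|$. Let $\cC'_\lambda\subset\cC_\lambda$ consist of those $F$ for which $F^\lambda$ vanishes at deep bundles.

\begin{prop}\label{adjoint}
The functor $\Phi_\lambda:\Perf(X^n)\to\cC_\lambda$ has a right adjoint, given for deep $P$ by
$$R_\lambda F=(\Psi_\lambda F)^0|_P\otimes\omega_{X^n}[n].$$
Its kernel is $\cC'_\lambda$. Moreover, suppose $F\in\cC_\lambda$ and $F^\lambda$ is a line bundle. Then for $y\in X^n$, every nonzero morphism $\bW_\lambda|_y\to F$ is an isomorphism on $\lambda$-components at deep bundles.
\end{prop}
\begin{proof}
Serre duality on $X^n$ and the projection formula give
$$\Hom(\Phi_\lambda A,F)=R\Gamma\big(\cB,\ \pr_{\cB*}(A^\vee\otimes\omega_{X^n}[n]\otimes\Psi_\lambda F)\big).$$
By Proposition \ref{lowering}(1), $\tp(\Psi_\lambda F)\le0$. By Proposition \ref{cohomology}, restriction to a deep $P$ identifies the right side with $\Hom(A,R_\lambda F)$ when $A$ is a fixed generator. It therefore does so for all $A$. The description of the kernel follows by applying Proposition \ref{lowering}(2),(3) $n$ times.

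For the last assertion, we have $\Hom(\bW_\lambda|_y,F)=(\Psi_\lambda F)^0|_{(P,y)}$. Each triangle \eqref{difference} expresses the next leading component as the fiber of a map between complexes in nonnegative degrees. Hence $H^0\Hom(\bW_\lambda|_y,F)$ injects into $F^\lambda|_{P'}$, up to a twist by a line, where $P'=P[\nu\sum y_j]$. This injection is restriction to a $T$-fixed point of the iterated Hecke stack lying over $P'$. So it factors through the induced map on $\lambda$-components at $P'$. A nonzero morphism is therefore nonzero on these lines at every deep $P'$.
\end{proof}

\subsection{Identification with symmetric powers}\label{symmetric} Let $\pi:X^n\to X^{(\lambda)}$ be the quotient by $S_\lambda=\prod S_{\lambda_i}$. It is finite and flat. Let $\cV_i$ be the vector bundle on $\cB\times X$ associated to $V_i$. Using underived invariants, put
$$\bV_\lambda=\big(\pi_*(\cV_{i_1}\boxtimes\dots\boxtimes\cV_{i_n})\big)^{S_\lambda}.$$
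Locally, the external product has a basis permuted by $S_\lambda$, with Young subgroups as stabilizers. The quotient of $X^n$ by a Young subgroup is smooth, hence flat over $X^{(\lambda)}$. So in every characteristic $\bV_\lambda$ is a vector bundle, and its formation commutes with base change on $\cB$.

Its weights are at most $\lambda$. At a point $D=(D_i)$ of $X^{(\lambda)}$, its $\lambda$-component is the norm line
$$\Nm_D(P):=\bigotimes_i\Nm_{D_i}(P_{\omega_i}).$$
For $A'\in\Perf(X^{(\lambda)})$, put $\Phi'_\lambda(A')=\pr_{\cB*}(\bV_\lambda\otimes A')\in\cC_\lambda$.

\begin{lemma}\label{norm}
There is a line bundle $\mathcal N$ on $X^n$ with $R_\lambda\Phi_\lambda'(A')\simeq\pi^*A'\otimes\mathcal N$, naturally in $A'$.
\end{lemma}
\begin{proof}
Put $\lambda(j)=\lambda-\omega_{i_1}-\dots-\omega_{i_j}$ and $S_j=X^{(\lambda(j))}\times X^j$. Embed $S_j$ in $X^{(\lambda)}\times X^j$ by
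$$(D',y_1,\dots,y_j)\mapsto\Big(D'+\sum_s y_s\omega_{i_s},\ y_1,\dots,y_j\Big).$$
We claim that, at deep bundles, the $\lambda(j)$-component of $\Psi_{i_j}\cdots\Psi_{i_1}\bV_\lambda$ is a line bundle on $\cT\times S_j$, placed in degree $j$. We also claim that it equals $\Nm_{D'}(P)$ up to a line bundle from $S_j$. The case $j=n$ proves the lemma, since $S_n$ is the graph of $\pi$.

Assume the claim for $j$, and put $i=i_{j+1}$. Let $\Delta_m\subset S_j\times X$ be the divisor $\{y\in D'_m\}$. The second arrow of \eqref{difference} is a map of line bundles whose ratio is $\cO(\Delta_i)$.

Suppose $y$ avoids $D'$ and $y_1,\dots,y_j$. Our complex depends only on the restriction of the bundle to a neighborhood of these points, so it is constant on $Y$. Since $R\Gamma(Y,\cO)=R\Gamma(Y_i,\cO)=k$, the arrow is invertible at $y$.

Its zero divisor is therefore a combination of the nonempty $\Delta_m$ and the divisors $\{y=y_s\}$. Their classes are linearly independent: for fixed $y$, they are pulled back from ample classes on distinct factors of $S_j$. Hence the zero divisor is $\Delta_i\simeq S_{j+1}$. Taking the cokernel and removing the factor $(P_{\omega_i})_y$ gives the claim for $j+1$.
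\end{proof}

\begin{prop}\label{block}
The functors $\cA_\lambda\to\cC_\lambda/\cC'_\lambda$ and $\Phi'_\lambda:\Perf(X^{(\lambda)})\to\cC_\lambda/\cC'_\lambda$ are fully faithful and have the same essential image. Hence $\cA_\lambda\simeq D^b(X^{(\lambda)})$.
\end{prop}
\begin{proof}
We drop the subscript $\lambda$. By Proposition \ref{adjoint}, $\cA$ is left orthogonal to $\cC'$. So morphisms out of objects of $\cA$ are the same in $\cC$ and in $\cC/\cC'$.

Twisting $\bW$ by $\mathcal N$ does not change $\cA$, so we may assume $\mathcal N$ is trivial. Let $\pi_\sharp=\pi_*(-\otimes\omega_\pi)$ be the left adjoint of $\pi^*$. Lemma \ref{norm} gives
\begin{equation}\label{Yoneda}
\Hom(\pi_\sharp A,A')\simeq\Hom(\Phi A,\Phi'A').
\end{equation}
By Yoneda's lemma, this map is $f\mapsto\Phi'(f)\circ u_A$ for a natural morphism $u_A:\Phi A\to\Phi'\pi_\sharp A$.

For a skyscraper sheaf $A=\cO_y$, the morphism $u_A:\bW|_y\to\bV|_{\pi(y)}$ is nonzero. By Proposition \ref{adjoint}, its cone lies in $\cC'$. Thus $R(u):R\Phi\to R\Phi'\pi_\sharp$ is a morphism of exact endofunctors of $\Perf(X^n)$ that is invertible on skyscrapers. The induced morphism of left adjoints becomes invertible after applying $\Hom(-,\cO_y)$, for every $y$. So it is invertible, and hence so is $R(u)$. Therefore every $u_A$ is invertible in $\cC/\cC'$.

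By \eqref{Yoneda}, $\Phi'$ now induces isomorphisms on morphisms out of the objects $\pi_\sharp A$. Since $\pi^*$ is conservative on quasi-coherent complexes, these objects generate $\Perf(X^{(\lambda)})$ as a thick subcategory \cite{N}. So $\Phi'$ is fully faithful. Both essential images are thick, since the source categories are idempotent complete, and both are generated by the objects $\Phi A$.
\end{proof}

\subsection{Generation}

\begin{thm}\label{main}
Let $k$ be an algebraically closed field of any characteristic. The subcategories
$$\cL^c\otimes\cA_\lambda\simeq D^b(X^{(\lambda)}),\qquad c\in\mathbf Z,\quad\lambda\text{ dominant},$$
form a full semiorthogonal decomposition of $\Perf^b(\cB)$. More precisely:
\begin{enumerate}
\item $\Hom(\cL^c\otimes\cA_\lambda,\ \cL^{c'}\otimes\cA_{\lambda'})=0$ if $(c',\lambda')\neq(c,\lambda)$ and $(c',|\lambda'|)\le(c,|\lambda|)$ lexicographically.
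\item Every object of $\Perf^b(\cB)$ is a finite iterated extension of objects of these subcategories.
\item An object involves only blocks with $c=0$ if and only if its weights, over all split bundles, form a finite set.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By Lemma \ref{kernel} and \eqref{weight of L}, we have $\cL^{c'-c}\otimes\cA_{\lambda'}\subset\cC'_\lambda$. Apply Proposition \ref{adjoint}.

(2) First suppose $\tp(F)=h$ is finite, and let $\lambda$ be dominant of height $h$. By Proposition \ref{adjoint}, $\Hom(A,F)$ has finite total dimension for $A\in\cA_\lambda$. By Proposition \ref{block} and \cite{BvdB}, this functor of $A$ is representable. So there is a map $A_\lambda\to F$, with $A_\lambda\in\cA_\lambda$, whose cone is right orthogonal to $\cA_\lambda$. This cone lies in $\cC'_\lambda$. By Lemma \ref{kernel}, its other components of height $h$ are those of $F$.

There are finitely many dominant weights of height $h$. After treating each of them, we reach a complex with $\tp<h$, by Corollary \ref{dominant}. Repeating, we remove finitely many objects of level zero and are left with a negative complex.

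Now let $F$ be arbitrary. By Proposition \ref{growth}(1), there are integers $c_-\le c_+$ with
$$\tp(F\otimes\cL^{-c_+})<\infty,\qquad\tp(F^\vee\otimes\cL^{c_-})<\infty.$$
Run the above procedure at level $c_+$. By Proposition \ref{growth}(2), we can then run it at level $c_+-1$, and continue down to level $c_-$. Let $F'$ be the remainder, so that $F'\otimes\cL^{-c_-}$ is negative.

Every object $E$ that was removed has level at least $c_-$, so $\tp(E^\vee\otimes\cL^{c_-})<\infty$. The same therefore holds for $F'$. Thus the heights of the weights of $F'\otimes\cL^{-c_-}$ at deep bundles are bounded below. Since this complex has $\tp=-\infty$, it has no weights at deep bundles. Hence $F'=0$.

(3) One direction is Lemma \ref{kernel}. For the other, take $c_-=c_+=0$ above.
\end{proof}

For example, the symmetric powers of the tangent complex satisfy (3). On the locus considered in \cite{Gr}, these are the graded pieces of the sheaf of crystalline differential operators.

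\begin{cor}\label{AB}
The category $\Perf^b(\cB)$ is generated, as a thick subcategory, by the complexes
$$\cL^c\otimes R\Gamma(X,\cV_{i_1}\otimes E_1)\otimes\dots\otimes R\Gamma(X,\cV_{i_n}\otimes E_n),\qquad c\in\mathbf Z,\quad n\ge0,\quad E_j\in\Pic(X).$$
Its algebraic $K$-theory is $\bigoplus_{c,\lambda}K_*(X^{(\lambda)})$.
\end{cor}
\begin{proof}
Take $c=0$ and $\lambda=\sum\omega_{i_j}$. The map $\pi^*\bV_\lambda\to\boxtimes_j\cV_{i_j}$ is an isomorphism on $\lambda$-components. So the displayed complex equals $\Phi'_\lambda(\pi_*\boxtimes_jE_j)$ in $\cC_\lambda/\cC_\lambda'$. Its constituent in $\cA_\lambda$ therefore corresponds to $\pi_*\boxtimes_jE_j$, and these objects generate $\Perf(X^{(\lambda)})$. Its other constituents have level zero and smaller height. The first assertion follows by induction on $|\lambda|$. The second follows from additivity of $K$-theory and its compatibility with filtered unions.
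\end{proof}

\section{Restriction to the moduli space of stable bundles}\label{moduli}

Finally, take $g\ge2$, $\hat G=GL_r$, and $\deg\delta$ prime to $r$. The stable locus $\cB^s$ is a $\mu_r$-gerbe over the smooth projective variety $SU_X(r,\delta)$. We identify $D^b(SU_X(r,\delta))$ with the complexes on $\cB^s$ on which $\mu_r$ acts trivially.

By \eqref{weight of L}, $\mu_r$ acts on $\cL$ by a generator of its character group. So for each $\lambda$ there is a unique $c(\lambda)\in\{0,\dots,r-1\}$ such that $\mu_r$ acts trivially on $\cL^{c(\lambda)}\otimes\cA_\lambda$. Let $\Pi$ be the set of dominant weights with
$$\langle\lambda,\omega_i^\vee\rangle\le(g-1)\,i(r-i)/2,\qquad 1\le i\le r-1,$$
and let $\Pi^\circ$ be the subset where all these inequalities are strict.

\begin{thm}\label{stable}
In every characteristic, the blocks
$$\cL^{c(\lambda)}\otimes\cA_\lambda\quad(\lambda\in\Pi),\qquad\cL^{c(\lambda)+r}\otimes\cA_\lambda\quad(\lambda\in\Pi^\circ)$$
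restrict fully faithfully to $D^b(SU_X(r,\delta))$ and remain semiorthogonal. In particular, the derived category of $\Sym^{n_1}X\times\dots\times\Sym^{n_{r-1}}X$ embeds in $D^b(SU_X(r,\delta))$ whenever all $n_i\le g-1$.
\end{thm}
\begin{proof}
Consider the unstable Harder--Narasimhan stratum with ranks $r_i$ and slopes $s_1>s_2>\cdots$. Let $\sigma$ be the rational cocharacter acting on the $i$-th graded piece with weight $\deg(\delta)/r-s_i$, conjugated so as to be dominant. At a graded bundle, $\cL$ has $\sigma$-weight $(\sigma,\sigma)=\langle\iota\sigma,\sigma\rangle$. The normal bundle of the stratum has positive weights, and its determinant has weight
$$\eta_\sigma=\sum_{i<j}r_ir_j(s_i-s_j)(s_i-s_j+g-1)=r(\sigma,\sigma)+(g-1)\langle2\rho,\sigma\rangle.$$

The stratum is an iterated vector bundle stack over the stack of graded bundles, and the direct image of its structure sheaf has nonnegative $\sigma$-weights. Filter local cohomology as in Lemma \ref{leading}. If all $\sigma$-weights of $F$ at graded bundles exceed $-\eta_\sigma$, then the local cohomology has no weight zero part, and so vanishes. If this holds for every stratum, then $R\Gamma(\cB,F)=R\Gamma(\cB^s,F)$. This is the argument of \cite{Te00,HL}. It uses only $\Gm$-weights, so it is valid in every characteristic.

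Let $E$ and $E'$ lie in two of the listed blocks, of levels $c$ and $c'$. A graded bundle degenerates to a split one. So by Lemma \ref{kernel}, the $\sigma$-weights of $E^\vee\otimes E'$ are at least
$$(c'-c)(\sigma,\sigma)-(g-1)\langle2\rho,\sigma\rangle,$$
with strict inequality if one of the two dominant weights lies in $\Pi^\circ$. Hence $\Hom(E,E')$ is unchanged by restriction when $c'-c>-r$. The same holds when $c'-c=-r$, since then $c\ge r$ and the first weight lies in $\Pi^\circ$. This proves full faithfulness, and semiorthogonality for $c'-c\ge-r$.

It remains to treat $-2r<c'-c<-r$. The canonical bundle $\det R\Gamma(X,\mathfrak{sl}_{r,P})$ has weight $-2r\,\iota(\mu(P))$, so it is $\cL^{-2r}$. By Serre duality on $SU_X(r,\delta)$, the complex $\Hom(E,E')$ is dual, up to shift, to $\Hom(E',E\otimes\cL^{-2r})$. The difference of levels now lies strictly between $-r$ and $0$. So the latter complex can be computed on $\cB$, where it vanishes by Theorem \ref{main}(1).
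\end{proof}

For $r=2$, this gives two copies of $D^b(\Sym^nX)$ for $n\le g-2$ and one for $n=g-1$, as in \cite{TT}.

\end{document}
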